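\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\bb}{\mathbf b}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Critical regularity for screened Vlasov--Poisson on the line]{The critical Gevrey regularity for the stability of vacuum in the one-dimensional screened Vlasov--Poisson system}
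\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much regularity is needed for small solutions of the screened Vlasov--Poisson system on the line to disperse at the free rates. The critical Gevrey index is $3$ for repulsive interactions and $2$ for attractive ones. Below this index, small compactly supported data lead to sharp decay and modified scattering. Above it, the decay estimates fail for arbitrarily small data. In particular, they fail in every Sobolev space and for both signs, in contrast with all higher dimensions. Thus the Gevrey-$2$ assumption in a theorem of Wei is optimal in the attractive case and can be weakened in the repulsive case. Both parts of the proof rest on a momentum shift governed by a forced Burgers equation, which we take from recent work of Huang.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

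\section{Introduction}
This paper concerns small solutions $f\ge0$ of the screened Vlasov--Poisson (or Vlasov--Yukawa) system on $\R_x\times\R_v$,
\begin{equation}\label{eq:VY}
\pr_tf+v\pr_xf+E\pr_vf=0,\qquad E=-\lambda\pr_x(1-\pr_x^2)^{-1}\rho,\qquad \rho=\int_\R f\,dv .
\end{equation}
The interaction is repulsive if $\lambda=1$ and attractive if $\lambda=-1$. As the system is autonomous, we may and do prescribe the datum $f_0$ at time $t=1$. Explicitly,
\begin{equation}\label{eq:E}
E(t,x)=\frac\lambda2\int_\R\sgn(x-x')e^{-|x-x'|}\rho(t,x')\,dx',\qquad
\|E\|_{L^\infty}\le\min\big\{\tfrac12\|f_0\|_{L^1},\|\rho\|_{L^\infty}\big\},
\end{equation}
and smooth solutions are global. Under free transport, a smooth localized datum of size $\ep$ produces a density and a field with
\begin{equation}\label{eq:free}
\|\rho(t)\|_{L^\infty}\les\ep t^{-1},\qquad \|E(t)\|_{L^\infty}\les\ep t^{-2}.
\end{equation}
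We say that the vacuum is stable in a class of data if \eqref{eq:free} holds for the nonlinear flow of all sufficiently small data in that class.

\subsection{Previous work}
For the unscreened system in three dimensions, stability of the vacuum goes back to Bardos and Degond \cite{BD85}, and modified scattering was obtained in \cite{CK16,IPWW22,FOPW23}. Screening improves the decay of the field and gives access to lower dimensions. Dispersive estimates for the screened system were proved by Choi, Ha and Lee \cite{CHL11} in the plane and by Duan \cite{Du22} in higher dimensions. Iacobelli, Rossi and Widmayer \cite{IRW} showed that small solutions scatter freely in every dimension $d\ge2$, using at most three derivatives of the data.

On the line, the estimates lose derivatives. The one-dimensional result of \cite{IRW} covers analytic data on a long but finite time interval. Wei \cite{Wei25} then proved sharp decay of the density and its derivatives for all times, for small data of Gevrey class $2$. To our knowledge, it has remained open whether the vacuum is stable in finite regularity, or in any Gevrey class of index larger than $2$.

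Our main tool comes from a different model. For the one-dimensional Vlasov--Poisson system with a repulsive harmonic potential, Huang \cite{Hu26} eliminates a nonintegrable force by shifting the momentum by a solution of a forced Burgers equation. He then controls the slope of this solution through a Riccati equation whose source has the sign of the interaction. Related phase corrections appear in \cite{GV00,HX26}.

The instabilities that we use are classical for homogeneous equilibria; see Penrose \cite{Pe60}, Guo and Strauss \cite{GS95}, and Han-Kwan and Hauray \cite{HH15}. For other long-time estimates that fail at insufficient regularity, by different mechanisms, see Bedrossian \cite{Be21} and Deng and Masmoudi \cite{DM23}.

\subsection{Main results}
Let $B_R\subset\R^2$ be the ball of radius $R$ centered at the origin. For $s>1$ set
\[
\|f\|_{s}=\sum_{k\ge0}\frac{\|\nabla_{x,v}^kf\|_{L^1}}{(k!)^s},\qquad\qquad
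s_\lambda=\begin{cases}3,&\lambda=1,\\ 2,&\lambda=-1.\end{cases}
\]
We begin with stability below the index $s_\lambda$.

\begin{theorem}\label{thm:1}
Let $1<s<s_\lambda$ and $R>0$. There is $\ep_0>0$ with the following property. If $f_0\ge0$ is supported in $B_R$ and $\ep:=\|f_0\|_s\le\ep_0$, then for all $k\ge0$ and $t\ge1$,
\begin{equation}\label{eq:decay}
\|\pr_x^k\rho(t)\|_{L^\infty}\les_k\ep t^{-1-k},\qquad \|\pr_x^kE(t)\|_{L^\infty}\les_k\ep t^{-2-k}.
\end{equation}
Moreover, there is $f_\infty\in C_c^\infty(\R^2)$ such that, with $\vr_\infty(v)=\int f_\infty(x,v)\,dx$,
\begin{equation}\label{eq:scatter}
\big\|f\big(t,x+tv+\lambda\vr_\infty'(v)\log t,\,v\big)-f_\infty(x,v)\big\|_{L^\infty_{x,v}}\les\ep t^{-1}\la\log t\ra^2 .
\end{equation}
\end{theorem}

Above $s_\lambda$ the vacuum is unstable.

\begin{theorem}\label{thm:2}
Let $s>s_\lambda$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
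\item Let $\lambda=1$. There are $c,R,\ep_0>0$ such that, for all $0<\ep\le\ep_0$ and $T\ge1$, some $f_0\ge0$ supported in $B_R$ satisfies
\[
\|f_0\|_s\le\ep,\qquad \sup_{t\ge T}t^{3/2}\|E(t)\|_{L^\infty}\ge c\sqrt\ep .
\]
\item Let $\lambda=-1$, $L\ge1$ and $\nu>0$. There is $R>0$ such that, for all $\ep>0$ and $T\ge1$, some $f_0\ge0$ supported in $B_R$ satisfies
\[
\|f_0\|_s\le\ep,\qquad \sup_{t\ge T}t\|\rho(t)\|_{L^\infty}\ge L,\qquad \sup_{t\ge T}t^{1+\nu}\|E(t)\|_{L^\infty}\ge L .
\]
\end{enumerate}
\end{theorem}

Without the support condition, the failure occurs along individual solutions and is typical. Let $\mathcal G^s_+$ be the complete metric space of all $f_0\ge0$ with $\|f_0\|_s<\infty$.

\begin{theorem}\label{thm:3}
Let $s>s_\lambda$. For all $f_0$ in a dense $G_\delta$ subset of $\mathcal G^s_+$ and all $\nu>0$,
\begin{align*}
&\limsup_{t\to\infty}t^{3/2+\nu}\|E(t)\|_{L^\infty}=\infty&&\text{if }\lambda=1,\\
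&\limsup_{t\to\infty}t\|\rho(t)\|_{L^\infty}=\limsup_{t\to\infty}t^{1+\nu}\|E(t)\|_{L^\infty}=\infty&&\text{if }\lambda=-1.
\end{align*}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The data in Theorem \ref{thm:2} tend to zero in $C^\infty$ as $\ep\to0$, with supports in a fixed ball. Hence \eqref{eq:free} does not follow from smallness in any weighted Sobolev norm, for either sign.
\item The new range for the decay estimates \eqref{eq:decay} is $\lambda=1$, $2<s<3$. For $s\le2$, including the attractive endpoint $s=2$, sharp decay is due to Wei \cite{Wei25}. We include $\lambda=-1$ in Theorem \ref{thm:1} because the proof covers it at no extra cost.
\item Two finer questions are not settled here in the repulsive case. One is the endpoint $s=3$. The other is whether the first bound in \eqref{eq:free} survives for $s>3$, although the second does not.
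\end{enumerate}
\end{remark}

\subsection{Difficulties and ideas of the proof}
At a late time $t$, the gas has density about $\ep/t$ and local velocity spread about $1/t$. Its plasma frequency $\sqrt{\ep/t}$ is not integrable in time, however small $\ep$ is. Consider a ripple of frequency $K$ in the variable $q=x/t$. Its wavelength is $t/K$, so it is unscreened until $t\sim K$. With attraction it undergoes the Jeans instability during this period and gains a factor $\exp(c\sqrt{\ep K})$. With repulsion a cold gas only oscillates. Growth then requires the thermal frequency $K/t^2$ to be comparable with the plasma frequency, and a two-stream profile gains $\exp(c(\ep K)^{1/3})$. These factors account for the two values of $s_\lambda$.

\subsubsection*{The momentum correction}
In lens variables the force has size $1/t$, which is not integrable. Following \cite{Hu26}, we absorb it into a solution $\Gamma$ of a forced Burgers equation. The shifted distribution $\sigma$ then has bounded support. For us it matters even more that the shift separates the cold dynamics, carried by $\Gamma$ and the density, from the thermal motion. The estimates for the pair $(\sigma,\Gamma)$ remain uniform as the gas cools.

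\subsubsection*{Stability}
When $\lambda=1$, the equations for $\Gamma$ and the density can be symmetrized. This is how we use the repulsive sign, since screening destroys the monotonicity of $\Gamma$ found in \cite{Hu26}. The symmetrizer degenerates at the vacuum, and the fluid equations are not closed. We handle both defects by adding the unsymmetrized energy with a frequency-dependent coefficient, in the spirit of the approximate energies for weakly hyperbolic equations \cite{CJS83}. The remaining loss is slightly more than one third of a derivative. It is absorbed by a decreasing Gevrey radius, as in \cite{LO97}.

\subsubsection*{Instability}
The function $\ep g(tv-x)$ is an exact solution of infinite mass. We perturb it periodically in $q$ on a long interval $[t_0,t_1]$ and follow an exponentially small mode up to a fixed small amplitude by Grenier's method \cite{Gr00}. For $\lambda=-1$, the Riccati equation for $\pr_q\Gamma$ then drives the density to any prescribed multiple of its mean.

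We cut this solution off at time $t_0$. Thanks to screening, the cutoff is not felt near $x=0$ unless the field has already become large. Finally, we solve backward from $t_0$ to $1$. As in the construction of wave operators in \cite{Hu26}, we separate the explicit leading part of $\Gamma$. The backward flow amplifies the perturbation by at most $\exp(C\sqrt{\ep t_0})$, which is harmless when $t_0/t_1$ is a small constant.

\subsection{Organization}
Section \ref{sec:pre} contains the change of variables and the multiplier estimates. The corrected system and its forward energy estimate are in Section \ref{sec:HJ}, and Theorem \ref{thm:1} is deduced in Section \ref{sec:scat}. Section \ref{sec:back} treats the backward problem, and Section \ref{sec:per} constructs the periodic solutions. Theorems \ref{thm:2} and \ref{thm:3} are proved in Section \ref{sec:inst}. Appendix \ref{app} recalls the theory on bounded time intervals.

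\section{Preliminaries}\label{sec:pre}
\subsection{Lens transform}
As in \cite{FOPW23}, set
\[
q=x/t,\qquad p=tv-x,\qquad f(t,x,v)=\gamma(t,q,p),\qquad \vr=\int_\R\gamma\,dp .
\]
Then \eqref{eq:VY} is equivalent to
\begin{equation}\label{eq:lens}
\pr_t\gamma+t^{-2}p\,\pr_q\gamma+\F\pr_p\gamma=0,\qquad \F=\F[\vr]=-\lambda t\,\pr_q(t^2-\pr_q^2)^{-1}\vr,
\end{equation}
and
\begin{equation}\label{eq:undo}
\rho(t,x)=t^{-1}\vr(t,x/t),\qquad E(t,x)=t^{-1}\F(t,x/t).
\end{equation}

\subsection{Notation}
The $L^2$ norm and inner product, in $q$ or in $(q,p)$, are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. If $\omega$ is the corresponding Fourier variable, we put $\xi=(1+|\omega|^2)^{1/2}$. A function of $\xi$ is identified with the Fourier multiplier it defines. For a positive locally Lipschitz $P(\xi)$ we write $\ord P=\xi P'/P$. A \emph{cutoff} is a compactly supported function $\psi$ of Gevrey class $3/2$, so that $|\hat\psi|\les e^{-c\xi^{2/3}}$.

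Two multipliers occur throughout:
\[
m=t^{-3/2}(t^2+\xi^2-1)^{1/2},\qquad r=t^{-2}\xi/m\qquad(t\ge1).
\]
Both have order in $[0,1]$, and
\begin{equation}\label{eq:mr}
t^{-1/2}\le m\le t^{-1/2}\xi,\qquad \frac1{2t}\le-\frac{\pr_tm}m\le\frac3{2t},\qquad \frac12\le\frac{r}{t^{-1/2}\min\{1,\xi/t\}}\le1 .
\end{equation}
In this notation,
\begin{equation}\label{eq:F}
\F=-\lambda t^{-2}m^{-2}\pr_q\vr,\qquad m|\hat\F|\le r|\hat\vr| .
\end{equation}

\subsection{Transport estimates}
We consider exponents $W(\xi)$ such that
\begin{equation}\label{eq:W}
0\le W\le2\xi^{3/5},\qquad W\text{ is nondecreasing},\qquad W/\xi\text{ is nonincreasing}.
\end{equation}
Such a function is subadditive. We set
\[
M=\xi^8e^W,\qquad [u]=\|\xi^2e^W\hat u\|_{L^1}\les\|\xi^4e^Wu\| .
\]

\begin{lemma}\label{lem:mult}
Let $A=Pe^W$. The following estimates are uniform in $P$ and $W$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
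\item If $|\ord P|\le12$, $F=F(q)$, and $\psi$ is a cutoff in $q$ or in $(q,p)$, then $\|A(\psi F)\|\les_\psi\|AF\|$.
\item If $A$ is nondecreasing and $u(q,p)$ is supported in $|p|\le R$, then $\|A\int p^ku\,dp\|\les_R\|Au\|$ for $k=0,1$.
\item If $0\le\ord P\le10$, $|\ord\ell|\le1$, $b$ is real and $\pr$ is a first-order derivative, then
\begin{align}
|\la A(b\,\pr u)-b\,\pr Au,\,w\ra|&\les[b]\,\|\la W\ra^{\frac12}Au\|\,\|\la W\ra^{\frac12}w\|+[u]\,\|\ell^{-1}Ab\|\,\|\ell w\|,\label{eq:comm}\\
|\la A(b\,\pr u),Au\ra|&\les[b]\,\|\la W\ra^{\frac12}Au\|^2+[u]\,\|\ell^{-1}Ab\|\,\|\ell Au\|.\label{eq:transp}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi,\xi',\xi''$ correspond to $\omega,\omega',\omega-\omega'$. For (a), use $A(\xi)\les A(\xi')(\xi'')^{12}e^{W(\xi'')}$ with $\omega'$ on the first axis, and then Young's inequality. For (b), apply the Cauchy--Schwarz inequality in $p$, and note that the multiplier in $q$ alone is dominated by the multiplier in $(q,p)$.

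For (c), suppose first that $\xi''\le\xi'/2$. Then $\xi\simeq\xi'$ and $W(\xi)\simeq W(\xi')$. Since $0\le(\log A)'\le(10+W)/\xi$,
\[
\xi'|A(\xi)-A(\xi')|\les\xi''e^{W(\xi'')}\la W(\xi)\ra^{\frac12}\la W(\xi')\ra^{\frac12}A(\xi').
\]
Otherwise $\xi,\xi'\le3\xi''$, so that $A(\xi)+A(\xi')\les A(\xi'')e^{W(\xi')}$. Since $\ell(\xi'')\le2\xi'\ell(\xi)$,
\[
\xi'|A(\xi)-A(\xi')|\les(\xi')^2e^{W(\xi')}\ell(\xi'')^{-1}A(\xi'')\,\ell(\xi).
\]
Young's inequality gives \eqref{eq:comm}. For \eqref{eq:transp}, take $w=Au$ and integrate $\la b\,\pr Au,Au\ra$ by parts.
\end{proof}

Unless another choice is indicated, (c) is used with $\ell=1$.

\section{A Hamilton--Jacobi correction and the energy estimate}\label{sec:HJ}
We now make the substitution of \cite[Section 3]{Hu26}. Let $\Gamma$ solve
\begin{equation}\label{eq:Burg}
\pr_t\Gamma+t^{-2}\Gamma\pr_q\Gamma=\F,
\end{equation}
which is the $q$-derivative of the Hamilton--Jacobi equation associated with \eqref{eq:lens}. Put $\sigma(t,q,p)=\gamma(t,q,p+\Gamma(t,q))$. The chain rule gives
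\begin{equation}\label{eq:sigma}
\pr_t\sigma+t^{-2}\bb\cdot\nabla_{q,p}\sigma=0,\qquad \bb=(p+\Gamma,\,-p\,\pr_q\Gamma).
\end{equation}
The field $\bb$ is divergence free and $\vr=\int\sigma\,dp$. Hence
\begin{equation}\label{eq:cont}
\pr_t\vr+t^{-2}\pr_q(\vr\Gamma+j)=0,\qquad j=\int_\R p\,\sigma\,dp .
\end{equation}
The correction stays smooth as long as $\pr_q\Gamma$ is bounded; see Appendix \ref{app}.

The characteristics of \eqref{eq:sigma} also give the following fact, in either time direction. If $\|\Gamma(t)\|_{W^{1,\infty}}\le Ct^{1/2}$ and $\sigma$ is supported in $B_R$ at one time, then $\sigma$ is supported in a ball depending only on $C$ and $R$. In that case we multiply $\bb$ by a fixed cutoff $\psi(q,p)$ equal to one on this ball, without changing \eqref{eq:sigma}.

\begin{proposition}\label{prop:fwd}
Under the assumptions of Theorem \ref{thm:1}, the solution of \eqref{eq:Burg} with $\Gamma(1)=0$ is global. There are $c,\alpha>0$ such that
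\[
\|e^{c\xi^\alpha}\sigma(t)\|+t^{-1/2}\|e^{c\xi^\alpha}\Gamma(t)\|\les\ep,\qquad t\ge1,
\]
and $\sigma(t)$ is supported in a fixed ball.
\end{proposition}

\begin{proof}
\textbf{Step 1. The energy.}
Choose $0<\delta\le1/20$ with $\alpha:=1/s_\lambda+2\delta<1/s$. Let $W=\phi(t)\xi^\alpha$, where $\phi$ is positive and decreasing with $\phi(1)=1$. It will be fixed in Step 4, and until then all constants are independent of it. Set
\[
\vt=1\quad\text{if }\lambda=-1,\qquad\qquad \vt=\min\{1,\ \xi^{1/3}t^{-1/2}+\xi^{-1/6}\}\quad\text{if }\lambda=1 .
\]
This multiplier is nonincreasing in $t$, its order lies in $[-\frac16,\frac13]$, and
\begin{equation}\label{eq:theta}
\vt\ge\max\{\xi^{-1/6},t^{-1/6}\},\qquad \min\{1,m\}\les\vt^3,\qquad \vt r\les t^{-1-\delta}\xi^{\alpha-\delta}.
\end{equation}
For the first bound, distinguish $\xi\le t$ from $\xi\ge t$. The second follows from the first and from $m\le t^{-1/2}+\xi t^{-3/2}$. For the third, use $r\le t^{-1/2}(\xi/t)^{\delta}$ with the term $\xi^{1/3}t^{-1/2}$, and $r\le t^{-1/2}(\xi/t)^{1/2+\delta}$ in the other cases.

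Define
\[
X=\vt^2M\sigma,\qquad Y=\vt mM\Gamma,\qquad N=\frac M{1+m},\qquad V=mN\Gamma,\qquad \ell=(\vt r)^{1/2}.
\]
If $\lambda=-1$, let $Z=(X,Y)$ and $\En=\|Z\|^2$. If $\lambda=1$, let
\[
Z=(X,Y,N\vr),\qquad \En=\|Z\|^2+\int_\R\vr V^2\,dq .
\]
Since $|\hat f_0|\les\ep e^{-c\xi^{1/s}}$, we have $\En(1)\les\ep^2$. We work on an interval where $\En\le c_*$, for a small constant $c_*\le1$. There, by \eqref{eq:mr} and \eqref{eq:theta},
\begin{equation}\label{eq:low}
[\sigma]+[\vr]\les\En^{1/2},\qquad \|\xi^7e^W\Gamma\|\le t^{1/2},\qquad |\hat V|\le t^{1/6}|\hat Y|,\qquad N|\hat\Gamma|\le t^{2/3}|\hat Y| .
\end{equation}
In particular, the support of $\sigma$ is bounded. Call a term \emph{admissible} if its absolute value is at most
\[
Ct^{-1-\delta}\|(W+\xi^{\alpha-\delta})^{1/2}Z\|^2 .
\]
Both $t^{-7/6}\|\la W\ra^{1/2}Z\|^2$ and $\|\ell Z\|^2$ are admissible.

\smallskip\noindent\textbf{Step 2. Estimates for $X$ and $Y$.}
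Write $\psi\bb=(\psi p,0)+\bb_\Gamma$, where $\bb_\Gamma=\psi\,(\Gamma,-p\pr_q\Gamma)$. By \eqref{eq:transp}, the first part contributes $O(t^{-2}\|\la W\ra^{1/2}X\|^2)$ to $\frac d{dt}\|X\|^2$. Lemma \ref{lem:mult}(a) and the identity $t^{-2}\xi=rm$ give
\[
[\bb_\Gamma]\les t^{1/2},\qquad t^{-2}\|\ell^{-1}\vt^2M\bb_\Gamma\|\les\|\ell^{-1}\vt^2rmM\Gamma\|=\|\ell Y\| .
\]
By \eqref{eq:transp} with this $\ell$, the contribution of $\bb_\Gamma$ is admissible as well.

In the equation for $Y$, the Burgers term contributes $O(t^{-3/2}\|\la W\ra^{1/2}Y\|^2)$. By \eqref{eq:F}, the force contributes at most $\|\ell M\vr\|\,\|\ell Y\|$. If $\lambda=-1$, then $\|\ell M\vr\|\les\|\ell X\|$ by Lemma \ref{lem:mult}(b). If $\lambda=1$, then $M\les N+\vt^2M$ by \eqref{eq:theta}, and so $\|\ell M\vr\|\les\|\ell Z\|$. Taking the time derivatives of the multipliers into account, we obtain
\begin{equation}\label{eq:XY}
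\frac12\frac d{dt}\|(X,Y)\|^2+\big\||\pr_tW|^{1/2}(X,Y)\big\|^2+\frac1{2t}\|Y\|^2\le\text{admissible terms}.
\end{equation}

\smallskip\noindent\textbf{Step 3. The cancellation for $\lambda=1$.}
Put
\[
\mathcal I=t^{-2}\la\vr V,\,m^{-1}\pr_qN\vr\ra .
\]
We first compute $\frac12\frac d{dt}\|N\vr\|^2$ from \eqref{eq:cont}. The derivative of the multiplier satisfies
\[
0\le\pr_t\log N-\pr_tW\les t^{-1}\min\{1,m\}\le t^{-7/6}\xi^{1/3}.
\]
The term containing $j$ is admissible, because $t^{-2}\xi N\les r\vt^3M=\ell^2\vt^2M$. By \eqref{eq:transp} and \eqref{eq:low}, the term containing $\Gamma\pr_q\vr$ is $O(t^{-4/3}\|\la W\ra^{1/2}Z\|^2)$. The remaining term is
\[
-t^{-2}\la N(\vr\pr_q\Gamma),N\vr\ra=-t^{-2}\la\vr\pr_qV,m^{-1}N\vr\ra-t^{-2}\la mN(\vr\pr_q\Gamma)-\vr\pr_qV,\,m^{-1}N\vr\ra .
\]
After an integration by parts, the first term on the right equals $\mathcal I+O(t^{-4/3}\|Z\|^2)$. To the second we apply \eqref{eq:comm}, with $m$ as the auxiliary multiplier. It is bounded by
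\[
Ct^{-2}\big([\varrho]\,\|\la W\ra^{\frac12}V\|\,\|\la W\ra^{\frac12}m^{-1}N\vr\|+[\Gamma]\,\|N\vr\|^2\big)\les t^{-4/3}\|\la W\ra^{\frac12}Z\|^2 .
\]
Therefore
\begin{equation}\label{eq:Nrho}
\frac12\frac d{dt}\|N\vr\|^2+\big\||\pr_tW|^{1/2}N\vr\big\|^2=\mathcal I+\text{admissible terms}.
\end{equation}

Next let $Q=-\pr_t\log(mN)$. By \eqref{eq:Burg} and \eqref{eq:F},
\begin{equation}\label{eq:V}
\frac12\frac d{dt}\int\vr V^2=-\lambda\mathcal I+\frac12\int V^2\pr_t\vr-t^{-2}\la\vr V,mN(\Gamma\pr_q\Gamma)\ra-\la\vr V,QV\ra .
\end{equation}
Since $\lambda=1$, the first term cancels $\mathcal I$ in \eqref{eq:Nrho}. The second is $O(t^{-7/6}\|Y\|^2)$, because $\|\pr_t\vr\|_{L^\infty}\les t^{-3/2}$. In the third, use \eqref{eq:comm} with $w=\vr V$ and integrate $\la\vr V,\Gamma\pr_qV\ra$ by parts. As $\|\la W\ra^{1/2}(\vr V)\|\les[\vr]\,\|\la W\ra^{1/2}V\|$, the result is
\[
O\big(t^{-3/2}\|\la W\ra^{1/2}V\|^2\big)=O\big(t^{-7/6}\|\la W\ra^{1/2}Y\|^2\big).
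\]

For the last term in \eqref{eq:V}, note that
\[
Q=|\pr_tW|+\frac1{t(1+m)}\Big(\frac32-\frac{t^2}{t^2+\xi^2-1}\Big).
\]
Thus $|\ord Q|\les1$ and, in the notation of Lemma \ref{lem:mult}, $Q(\xi)\les\xi''Q(\xi')$. Separating the same two frequency regions as in that lemma, we find
\[
|Q(\xi)^{1/2}-Q(\xi')^{1/2}|\les(\xi'')^2(\xi\xi')^{-1/2}Q(\xi')^{1/2}.
\]
Since $\vr\ge0$ and $\xi^{-1/2}\le\vt$, it follows that
\[
-\la\vr V,QV\ra\le-\int\vr\,(Q^{1/2}V)^2+C[\vr]\,\|\xi^{-1/2}Q^{1/2}V\|^2\le Cc_*^{1/2}\|Q^{1/2}Y\|^2 .
\]
For small $c_*$, this is at most half of the dissipation in \eqref{eq:XY}.

\smallskip\noindent\textbf{Step 4. Conclusion.}
For both signs we have shown that
\[
\En'+\big\||\pr_tW|^{1/2}Z\big\|^2\le C_0t^{-1-\delta}\|(W+\xi^{\alpha-\delta})^{1/2}Z\|^2 .
\]
Let $\phi'=-2C_0t^{-1-\delta}\phi$. Then $\phi(\infty)>0$, and so $\xi^{\alpha-\delta}\le W+C$. Hence $\En'\le Ct^{-1-\delta}\En$ and $\En\les\ep^2$. This closes the bootstrap if $\ep_0$ is small.

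To justify the computation for a solution known only to be smooth, fix a bounded time interval and replace $\xi$ by $\min\{\xi,\Xi\}$ in $W$ and in $\xi^{\alpha-\delta}$. The rates $\vt r$ and $t^{-1}\min\{1,m\}$ are at most $1$, so every estimate persists for large $\Xi$. Then let $\Xi\to\infty$.
\end{proof}

\section{Modified scattering}\label{sec:scat}
\begin{proof}[Proof of Theorem \ref{thm:1}]
All bounds in this paragraph hold in $C^k$ for every $k$. Proposition \ref{prop:fwd} gives $\sigma,\vr=O(\ep)$ and $\Gamma=O(\ep t^{1/2})$. Hence $\F=O(\ep/t)$, and \eqref{eq:decay} follows from \eqref{eq:undo}. By \eqref{eq:Burg} we have $\pr_t\Gamma=O(\ep/t)$, so in fact $\Gamma=O(\ep\log t)$. Then \eqref{eq:sigma} shows that $\sigma=\sigma_\infty+O(\ep t^{-1}\la\log t\ra)$ for some $\sigma_\infty\in C_c^\infty$. Set $\vr_\infty=\int\sigma_\infty\,dp$. The identity
\begin{equation}\label{eq:Fexp}
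\F[\vr]+\lambda t^{-1}\pr_q\vr=-\lambda t^{-1}(t^2-\pr_q^2)^{-1}\pr_q^3\vr
\end{equation}
and \eqref{eq:Burg} give $\pr_t(\Gamma+\lambda\vr_\infty'\log t)=O(\ep t^{-2}\la\log t\ra^2)$. Thus, for some smooth $B_\infty=O(\ep)$,
\[
\Gamma=-\lambda\vr_\infty'\log t+B_\infty+O(\ep t^{-1}\la\log t\ra^2).
\]

Define $f_\infty(x,v)=\sigma_\infty(v,-x-B_\infty(v))$, so that $\int f_\infty\,dx=\vr_\infty$. The first term in \eqref{eq:scatter} equals
\[
\sigma\big(t,q,-x-\lambda\vr_\infty'(v)\log t-\Gamma(t,q)\big),\qquad q=v+t^{-1}\big(x+\lambda\vr_\infty'(v)\log t\big).
\]
This expression and $f_\infty$ both vanish unless $|x|\les\la\log t\ra$. In that range $|q-v|\les t^{-1}\la\log t\ra$, and \eqref{eq:scatter} follows from the expansions of $\sigma$ and $\Gamma$.
\end{proof}

\section{The backward problem}\label{sec:back}
We fix two profiles for the rest of the paper. The first is a cutoff $\chi\ge0$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. The second is $g=G^2$, where $G\ge0$ is an even cutoff supported in $\{\frac12\le|p|\le1\}$. We require that, for some $p_0\in(\frac12,1)$,
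\begin{equation}\label{eq:g}
\int_\R g\,dp=1,\qquad (p_0-p)g'(p)\ge0\quad\text{for }p>0 .
\end{equation}
Motivated by Section \ref{sec:scat}, we set
\[
\sigma_*=\ep\chi(q)g(p),\qquad \Gamma_*=-\lambda\ep\chi'(q)\log t .
\]

\begin{proposition}\label{prop:back}
There are $C_1,\ep_1,R_1>0$, depending only on $\chi$ and $g$, with the following property. Let $0<\alpha\le\frac12$, $0<\ep\le\ep_1$ and $t_0\ge1$. Suppose that $\sigma(t_0)\ge0$ is supported in $[-2,2]^2$ and that
\begin{equation}\label{eq:final}
\|\xi^8e^{\xi^\alpha}(\sigma-\sigma_*)(t_0)\|+\|\xi^8e^{\xi^\alpha}(\Gamma-\Gamma_*)(t_0)\|\le\ep t_0^{-1/2}e^{-2C_1\sqrt{\ep t_0}} .
\end{equation}
Let $f$ be the solution of \eqref{eq:VY} determined by $(\sigma,\Gamma)(t_0)$. Then $f(1)$ is supported in $B_{R_1}$, and $\|f(1)\|_s\les_{s,\alpha}\ep$ for every $s>1/\alpha$.
\end{proposition}

\begin{proof}
The differences $\tilde\sigma=\sigma-\sigma_*$ and $B=\Gamma-\Gamma_*$ satisfy
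\begin{align*}
\pr_t\tilde\sigma+t^{-2}\bb\cdot\nabla\tilde\sigma&=-t^{-2}\bb\cdot\nabla\sigma_*,\\
\pr_tB+t^{-2}\Gamma\pr_qB&=\F\big[{\textstyle\int}\tilde\sigma\,dp\big]-t^{-2}\Gamma\pr_q\Gamma_*+\big(\F[\ep\chi]-\pr_t\Gamma_*\big).
\end{align*}
Let $W(t,\xi)$ satisfy \eqref{eq:W} and increase with $t$. Put
\[
X=\ep^{-1}m^{-1}M\tilde\sigma,\qquad Y=\ep^{-1/2}MB,\qquad Z=(X,Y),\qquad \ell=r^{1/2}.
\]
Assume that $\|Z\|\le A_0$ on an interval ending at $t_0$, where $A_0\ge1$ and $\sqrt\ep A_0\le1$. Then $\|M\Gamma\|\les\la\log t\ra$. Hence the support of $\sigma$ lies in a fixed ball, and we may insert the cutoff $\psi$. The implicit constants below do not depend on $W$ or $A_0$.

Split $\psi\bb=\bb_*+\bb_B$, where $\bb_B=\psi\,(B,-p\pr_qB)$. By \eqref{eq:mr} and Lemma \ref{lem:mult}(a),
\[
t^{-2}\big([\bb_*]+[\bb_B]+\|m^{-1}M\bb_*\|\big)\les t^{-5/4},\qquad t^{-2}\|\ell^{-1}m^{-1}M\bb_B\|\les\sqrt\ep\,\|\ell Y\| .
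\]
The two $L^2$ bounds also hold for $\ep^{-1}\bb_*\cdot\nabla\sigma_*$ and $\ep^{-1}\bb_B\cdot\nabla\sigma_*$, respectively. Moreover, $[\tilde\sigma]\les\ep\|X\|$. By \eqref{eq:transp}, the transport and source terms in the first equation contribute to $\frac d{dt}\|X\|^2$ at most a constant times
\begin{equation}\label{eq:backterms}
t^{-5/4}\big(1+\|\la W\ra^{1/2}Z\|^2\big)+A_0\sqrt\ep\,\|\ell Z\|^2 .
\end{equation}

In the second equation, the first term on the right contributes $O(\sqrt\ep\,\|\ell X\|\,\|\ell Y\|)$, by \eqref{eq:F} and Lemma \ref{lem:mult}(b). By \eqref{eq:Fexp} and Lemma \ref{lem:mult}(a), the other two sources are $O(\ep t^{-2}\la\log t\ra^2)$ in the norm $\|M\cdot\|$. The transport term contributes $O(t^{-2}\la\log t\ra\|\la W\ra^{1/2}Y\|^2)$. All these contributions are again bounded by \eqref{eq:backterms}. Since $m^{-1}$ increases with $t$, we obtain, with $C_0=C_0(\chi,g)$,
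\[
-\frac12\frac d{dt}\|Z\|^2+\|(\pr_tW)^{1/2}Z\|^2\le C_0t^{-5/4}\big(1+\|(1+W)^{1/2}Z\|^2\big)+C_0A_0\sqrt\ep\,\|r^{1/2}Z\|^2 .
\]

Now choose $A_0=2e^{4C_0}$, $C_1=2C_0A_0e^{4C_0}$ and
\[
W(t,\xi)=\exp(-4C_0t^{-1/4})\Big(\xi^\alpha+C_1\sqrt\ep\int_1^tr(t',\xi)\,dt'\Big).
\]
By \eqref{eq:mr}, the integral is at most $\min\{4\sqrt\xi,2\sqrt t\}$. Thus \eqref{eq:W} holds for small $\ep_1$, and \eqref{eq:final} implies $\|Z(t_0)\|\le1$. Furthermore,
\[
\pr_tW\ge C_0t^{-5/4}W+2C_0A_0\sqrt\ep\,r .
\]
Gr\"onwall's inequality gives $1+\|Z\|^2\le2e^{8C_0}=A_0^2/2$, which closes the bootstrap on $[1,t_0]$. As before, the computation is justified by using $W(t,\min\{\xi,\Xi\})$ with $\Xi\ge t_0$. This is allowed because $r(t,\xi)\le2r(t,\min\{\xi,\Xi\})$.

At $t=1$ we conclude that $|\nabla^k\sigma|\le\ep C^{k+1}(k!)^{1/\alpha}$ and $|\pr_q^k\Gamma|\le C^{k+1}(k!)^{1/\alpha}$. We have $f(1,x,v)=\sigma(1,x,v-x-\Gamma(1,x))$, and Gevrey classes are stable under composition. Hence $|\nabla^kf(1)|\le\ep C^{k+1}(k!)^{1/\alpha}$ with a larger $C$, and $f(1)$ is supported in a fixed ball. Summing over $k$ finishes the proof.
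\end{proof}

\section{Growing periodic solutions}\label{sec:per}
Fix $\ep>0$ and $0<d\le\frac12$, and let $t_0=d^2t_1$. In this section $o(1)$ refers to the limit $t_1\to\infty$ and is uniform in the other variables. For a frequency $K$ to be chosen, put
\[
\tau=2\sqrt{\ep t},\qquad y=Kq,\qquad \kappa=K\ep^{-1/2}t^{-3/2},\qquad \mu=t/K .
\]
The times $t_1$ and $t_0$ correspond to $\Lambda:=2\sqrt{\ep t_1}$ and $\tau_0:=d\Lambda$. We look for solutions of \eqref{eq:Burg}--\eqref{eq:sigma} of the form
\begin{equation}\label{eq:ansatz}
\bar\sigma=\ep S(\tau,y,p),\qquad \bar\Gamma=\kappa^{-1}U(\tau,y),
\end{equation}
where $S$ and $U$ are $2\pi$-periodic in $y$ and $U$ has mean zero. In terms of $a=\pr_yU$ and $n=\int S\,dp$, the equations become
\begin{equation}\label{eq:per}
\begin{aligned}
&\pr_\tau S+(\kappa p+U)\pr_yS-a\,p\,\pr_pS=0,\\
&\pr_\tau a+U\pr_ya+a^2+\frac3\tau a=\lambda\mathcal Mn,\qquad \mathcal M=-\pr_y^2(\mu^2-\pr_y^2)^{-1}.
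\end{aligned}
\end{equation}
The second line is the analogue of the Riccati equation in \cite{Hu26}. The system has the equilibrium $(g,0)$, and it is regular in the cold limit $\kappa\to0$.

\subsection{The linearized problem}
On $\mathcal X=L^2(-1,1)\times\mathbb C$, consider the bounded operators
\[
L_k(h,a)=\Big(-ikp\,h+a\,pg',\ \lambda\int h\,dp\Big),\qquad k\in\R,
\]
and let $k_c=(\int g\,p^{-2}\,dp)^{1/2}$.

\begin{lemma}\label{lem:spec}
The spectrum of $L_k$ outside $i\R$ is as follows.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $\lambda=-1$ and $k=0$, it consists of the simple eigenvalues $\pm1$.
\item If $\lambda=1$ and $|k|\ge k_c$, it is empty.
\item If $\lambda=1$ and $0<|k|<k_c$, it consists of two simple real eigenvalues $\pm z_k$. Here $z_k>0$ is continuous in $k$ and tends to $0$ as $|k|\to k_c$.
\end{enumerate}
An eigenvalue $z\notin i\R$ has the eigenvector $\frac\lambda z\big(\frac{pg'}{z+ikp},1\big)$, whose first component has integral $1$.
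\end{lemma}

\begin{proof}
Let $z\notin i\R$. Eliminating $h$, we see that the Schur complement of $z-L_k$ is
\[
z-\lambda\int\frac{pg'}{z+ikp}\,dp=z\Big(1+\lambda\int\frac{g}{(z+ikp)^2}\,dp\Big).
\]
The spectrum outside $i\R$ is the zero set of this function, and simple zeros are algebraically simple eigenvalues. This proves (a) and the formula for the eigenvector.

Let $\lambda=1$, $k\ne0$ and $w=-z^2/k^2\notin[0,\infty)$. Since $g$ is even, the equation for the zeros reads $k^2=\int_0^\infty2pg'(p)(p^2-w)^{-1}dp$. Multiplying by $p_0^2-w$ turns it into
\[
\mathcal H(w):=\int_0^\infty\frac{2pg'(p)(p_0^2-p^2)}{p^2-w}\,dp-1+k^2(w-p_0^2)=0 .
\]
The numerator is nonnegative by \eqref{eq:g}. Hence $\operatorname{Im}\mathcal H(w)$ has the sign of $\operatorname{Im}w$, and $\mathcal H'>0$ on $(-\infty,0]$. As $\mathcal H(-\infty)=-\infty$ and $\mathcal H(0)=p_0^2(k_c^2-k^2)$, (b) and (c) follow.
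\end{proof}

We also need a classical fact on slowly varying equations; compare \cite{DK74}.

\begin{lemma}\label{lem:slow}
Let $A(\vs)$, $\vs_0\le\vs\le\vs_1$, be a norm-continuous family of bounded operators, and let $z(\vs)=\max\Re\operatorname{spec}A(\vs)$. Consider $w'=(A(\tau/\Lambda)+o(1))w$ on $[\vs_0\Lambda,\vs_1\Lambda]$. For each $\eta>0$ and all large $\Lambda$, the following holds with $C$ independent of $\Lambda$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\|w(\vs\Lambda)\|\le C\exp\big(\Lambda\int_{\vs'}^{\vs}(z+\eta)\big)\|w(\vs'\Lambda)\|$ for $\vs'\le\vs$.
\item Suppose that $z(\vs)$ is an isolated simple eigenvalue with spectral projection $\Pi(\vs)$, and that the rest of the spectrum has smaller real part. If $w(\vs_0\Lambda)$ lies in the range of $\Pi(\vs_0)$, then
\[
\|w(\vs\Lambda)\|\le C\exp\Big(-\Lambda\int_\vs^{\vs_1}(z-\eta)\Big)\|w(\vs_1\Lambda)\|,\qquad \|(1-\Pi(\vs_1))w(\vs_1\Lambda)\|=o(1)\|w(\vs_1\Lambda)\| .
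\]
\end{enumerate}
\end{lemma}

\begin{proof}
The spectral radius formula and compactness give $\|e^{TA(\vs)}\|\le Ce^{T(z(\vs)+\eta/2)}$ for all $T\ge0$ and all $\vs$. Fix $T$ with $Ce^{-\eta T/2}\le\frac12$. On an interval of length $T$ starting at $\vs\Lambda$, the propagator is $e^{TA(\vs)}+o(1)$. Multiplying over consecutive intervals gives (a).

In (b), the same reasoning provides $T$ such that $\|e^{TA}(1-\Pi)\|\le\frac14e^{Tz}$ for all $\vs$. Let $\theta_i$ be the ratio $\|(1-\Pi)w\|/\|\Pi w\|$ after $i$ steps, so that $\theta_0=0$. While $\theta_i\le1$, one step multiplies $\|\Pi w\|$ by $e^{Tz}+o(1)$ and gives $\theta_{i+1}\le\frac12\theta_i+o(1)$. Thus $\theta_i=o(1)$ uniformly in $i$, and both claims follow.
\end{proof}

We now fix the frequency. With $0<\nu<1$, let
\begin{equation}\label{eq:K}
K=t_1^{1+\nu/2}\quad\text{if }\lambda=-1,\qquad\qquad K=\tfrac23k_c\,\ep^{1/2}t_1^{3/2}\quad\text{if }\lambda=1 .
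\end{equation}
Write $\vs=\tau/\Lambda$. For $d\le\vs\le2$ we have $\mu=o(1)$ and $\kappa=k(\vs)+o(1)$, where $k(\vs)=0$ if $\lambda=-1$ and $k(\vs)=\frac23k_c\vs^{-3}$ if $\lambda=1$.

Let $\mathcal L(\tau)$ be the linearization of \eqref{eq:per} at $(g,0)$. On the mode $e^{ily}$ with fixed $l\ne0$ it equals $L_{lk(\vs)}+o(1)$. On the mode $l=0$ it vanishes, since $a$ has mean zero. For $0<\vs\le1$ let $z(\vs)=\max\Re\operatorname{spec}L_{k(\vs)}$. By Lemma \ref{lem:spec}, $z$ is continuous and nonnegative, $z(1)>0$, and $z(\vs)$ bounds the real part of the spectrum of every $L_{lk(\vs)}$, $l\neq0$. Define
\[
\eta=\frac1{16}\inf_{0\le\vs<1}\frac1{1-\vs}\int_\vs^1z>0,\qquad \zeta=\frac34z+\eta,\qquad \A(\tau)=\exp\Big(-\Lambda\int_{\tau/\Lambda}^1\zeta\Big).
\]
The number $\eta$ depends only on $g$ and $\lambda$. Note that $\A(\tau_0)\le e^{-\eta\Lambda/2}$ and $z+\eta\le\frac32\zeta$.

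\begin{lemma}\label{lem:mode}
For large $t_1$ there is a solution $e^{iy}w(\tau)$, $w=(h_1,a_1)$, of the linearized system such that
\[
\|w(\tau)\|_{\mathcal X}\les\A(\tau)\quad\text{on }[\tau_0,\Lambda],\qquad \int h_1(\Lambda)\,dp=1,\qquad a_1(\Lambda)=\frac\lambda{z(1)}+o(1).
\]
Moreover, $h_1(\tau_0)=pg'b$, where
\begin{equation}\label{eq:b}
b(p)=\frac{a_1(\tau_*)e^{ip\Phi(\tau_*)}}{z(\vs_*)+ik(\vs_*)p}-\int_{\tau_0}^{\tau_*}a_1(\tau)e^{ip\Phi(\tau)}\,d\tau,\qquad \Phi(\tau)=\int_{\tau_0}^\tau\kappa .
\end{equation}
Here $\tau_*=\vs_*\Lambda$, where $\vs_*$ is independent of $t_1$ and $z(\vs_*)>0$. For every $i\geq0$,
\[
|a_1(\tau_*)|+\int_{\tau_0}^{\tau_*}|a_1|\,d\tau+\|b\|_{C^i}\les_i\A(\tau_0).
\]
\end{lemma}

\begin{proof}
If $\lambda=-1$, take $\vs_*=d$. If $\lambda=1$, then $z$ vanishes exactly for $\vs\le(2/3)^{1/3}$, and we take $\vs_*$ slightly larger than this value, so that $2\int_0^{\vs_*}z\le\eta$. Let $w(\tau_*)$ be an eigenvector of $L_{k(\vs_*)}$ for the eigenvalue $z(\vs_*)$. By Lemma \ref{lem:slow}(b), we can normalize $w$ to have the stated values at $\Lambda$. Since $\int_\vs^1(z-\eta)\ge\int_\vs^1\zeta$, the same lemma gives $\|w\|\les\A$ on $[\tau_*,\Lambda]$.

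If $\lambda=1$, apply Lemma \ref{lem:slow}(a) backward from $\tau_*$, using that the spectrum is symmetric. Let $I=\int_0^1z$, so that $I\ge16\eta$. We obtain
\[
\|w(\tau)\|\les e^{-\Lambda(I-2\eta)}\le e^{-\Lambda(\frac34I+2\eta)}\le e^{-\eta\Lambda}\A(\tau_0),\qquad \tau_0\le\tau\le\tau_* .
\]
Formula \eqref{eq:b} comes from integrating $(e^{ip\Phi}h_1)'=e^{ip\Phi}a_1pg'$. For $\lambda=1$, the last bound follows because $\Phi=O(\Lambda)$ and $e^{-\eta\Lambda}$ absorbs all powers of $\Lambda$. For $\lambda=-1$, $b$ is the constant $a_1(\tau_0)$.
\end{proof}

\subsection{Nonlinear growth}
To keep the distribution nonnegative, we prescribe
\begin{equation}\label{eq:seed}
S(\tau_0)=\big(G+\beta\,pG'\Re(e^{iy}b)\big)^2,\qquad a(\tau_0)=\beta\Re\big(e^{iy}a_1(\tau_0)\big).
\end{equation}

\begin{proposition}\label{prop:grow}
There is $\beta\in(0,\frac14)$, depending only on $g$, $\lambda$ and $d$, such that the following holds for large $t_1$. The solution of \eqref{eq:per}, \eqref{eq:seed} is smooth on $[\tau_0,\Lambda]$, is supported in $|p|\le2$, and satisfies $\|(S-g,a)\|_{C^1}\le1$. At $\tau=\Lambda$,
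\begin{equation}\label{eq:exit}
|n-1-\beta\cos y|+\Big|a-\frac{\lambda\beta}{z(1)}\cos y\Big|\le\frac\beta{10}.
\end{equation}
\end{proposition}

\begin{proof}
The perturbation $u=(h,a)=(S-g,a)$ solves $\pr_\tau u=\mathcal Lu+\mathcal B(u,u)$, where
\[
\mathcal B(u,\tilde u)=\big(-U\pr_y\tilde h+a\,p\,\pr_p\tilde h,\ -\pr_y(U\tilde a)\big).
\]
Let $u_1=\Re(e^{iy}w)$. For $i\ge2$ solve
\[
\pr_\tau u_i=\mathcal Lu_i+\sum_{0<i'<i}\mathcal B(u_{i'},u_{i-i'}),
\]
with $u_2(\tau_0)=\big((pG'\Re(e^{iy}b))^2,0\big)$ and $u_i(\tau_0)=0$ for $i\ge3$. Each $u_i$ is a trigonometric polynomial of degree at most $i$ in $y$, supported in $|p|\le1$. We claim that
\begin{equation}\label{eq:ui}
\|u_i(\tau)\|_{H^k}\les_{i,k}\A(\tau)^i\qquad\text{for all }i\ge1,\ k\ge0 .
\end{equation}

We use induction on $i$, and for each $i$ on $k$. For $k=0$, the case $i=1$ is Lemma \ref{lem:mode}. For $i\ge2$, apply Lemma \ref{lem:slow}(a) to the finitely many modes involved. Duhamel's formula bounds $\|u_i(\tau)\|$ by a constant times
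\[
\Big(\frac{\A(\tau)}{\A(\tau_0)}\Big)^{3/2}\A(\tau_0)^i+\int_{\tau_0}^\tau\Big(\frac{\A(\tau)}{\A(\tau')}\Big)^{3/2}\A(\tau')^i\,d\tau'\les\A(\tau)^i,
\]
because $\A'\ge\eta\A$. For $k\ge1$, derivatives in $y$ are harmless. The $k$-th $p$-derivative of the first component solves a transport equation with velocity $\kappa p$. Its source involves only quantities already bounded by $C\A^i$, and its initial value is $O(\A(\tau_0)^i)$ by Lemma \ref{lem:mode}. Integrating in time proves \eqref{eq:ui}.

Set $u^J=\sum_{i\le J}\beta^iu_i$ and $e=u-u^J$, with $J\ge2$. Then $e(\tau_0)=0$ and
\[
\pr_\tau e=\mathcal Le+\mathcal B(u,e)+\mathcal B(e,u^J)+O_{H^3}\big(C_J(\beta\A)^{J+1}\big).
\]
Suppose that $\|u^J\|_{H^4}+\|e\|_{H^3}\le1$ and that the support lies in $|p|\le2$. The operator $\mathcal L$ is a transport by $\kappa p$ plus an operator bounded on $H^3$, uniformly in $t_1$. The $H^3$ energy estimate for transport equations in two variables therefore gives
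\[
\frac d{d\tau}\|e\|_{H^3}\le C_*\|e\|_{H^3}+C_J(\beta\A)^{J+1},
\]
with $C_*$ independent of $J$, $\beta$ and $t_1$. Choose $J$ with $(J+1)\eta\ge C_*+1$. Then $\|e\|_{H^3}\le C_J(\beta\A)^{J+1}$. Along characteristics, $|p|$ changes by a factor of at most $\exp\int\|a\|_{L^\infty}\le e^{C\beta}$. For small $\beta$ the bootstrap closes. Finally, $u(\Lambda)=\beta u_1(\Lambda)+O(\beta^2)$ in $C^1$, which gives \eqref{eq:exit}.
\end{proof}

\subsection{Focusing for attractive interactions}
In a cold gas, the specific volume obeys a linear equation along particle paths \cite{Ze70}. The corrected variables make this usable for the kinetic equation.

\begin{proposition}\label{prop:focus}
Let $\lambda=-1$, $H\ge2$ and $T_*=\log(4/\beta)$. There is $A=A(H,\beta,g)$ such that, for large $t_1$, the solution of Proposition \ref{prop:grow} extends to a time $\tau_2\le\Lambda+T_*$ with $\max_yn(\tau_2)=H$. On $[\Lambda,\tau_2]$ it satisfies
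\begin{equation}\label{eq:boot}
\|(S,a)\|_{C^1}\le A,\qquad n\ge1/A,\qquad |p|\le A\ \text{ on }\operatorname{supp}S .
\end{equation}
\end{proposition}

\begin{proof}
Consider the maximal subinterval of $[\Lambda,\Lambda+T_*]$ starting at $\Lambda$ on which \eqref{eq:boot} holds and $n\le H$. The density is nonnegative, and its conserved mean is $1+o(1)$. Expanding in Fourier series, we get $\mathcal Mn=n-1+O(\mu^2)+o(1)$. With $D=\pr_\tau+U\pr_y$, the system \eqref{eq:per} thus gives
\[
Dn=-an+o(1),\qquad Da+a^2=1-n+o(1).
\]
Consequently,
\begin{equation}\label{eq:volume}
D\Big(\frac1n-1\Big)=\frac an+o(1),\qquad D\Big(\frac an\Big)=\frac1n-1+o(1).
\end{equation}

For large $t_1$, this bounds $1/n$ and $a/n$ independently of $A$. Since $n\le H$, the same is true of $a$, and hence of the support. With $\mathbf D=D+\kappa p\pr_y-ap\pr_p$, we have
\begin{gather*}
\mathbf D\pr_pS=a\pr_pS-\kappa\pr_yS,\qquad \mathbf D\pr_yS=-a\pr_yS+p\,\pr_ya\,\pr_pS,\\
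D\pr_ya=-3(a+\tau^{-1})\pr_ya-\mathcal M\pr_yn .
\end{gather*}
Since $\kappa A\le1$ for large $t_1$, the first equation bounds $\pr_pS$ independently of $A$. The other two then form a linear system with bounded coefficients, because $\mathcal M$ has norm at most $2$ on $L^\infty$. So \eqref{eq:boot} improves if $A$ is large. The interval can therefore end only when $\max n=H$ or when $\tau=\Lambda+T_*$.

By \eqref{eq:exit}, both $1/n-1$ and $a/n$ are at most $-\beta/2$ at $(\tau,y)=(\Lambda,0)$. Along the characteristic of $D$ from this point, \eqref{eq:volume} gives
\[
0<\frac1n\le1-\frac\beta2e^{\tau-\Lambda}+o(1).
\]
This excludes $\tau=\Lambda+T_*$.
\end{proof}

\section{Instability of the vacuum}\label{sec:inst}
\begin{proof}[Proof of Theorem \ref{thm:2}]
\textbf{Step 1. Parameters.}
Choose $\alpha$ with $1/s<\alpha<1/s_\lambda$. If $\lambda=-1$, decrease $\nu$ so that $\nu<1$ and $\alpha(1+\nu/2)<\frac12$. By \eqref{eq:K}, for both signs,
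\begin{equation}\label{eq:Kalpha}
K^\alpha=o(\Lambda).
\end{equation}
Fix $d\le\frac12$ with $C_1d\le\eta/4$, where $C_1$ comes from Proposition \ref{prop:back}. This determines $\beta$, and we set $c_0=d^2/8$. We then fix a sufficiently small $\ep$. Finally, we take $t_1$ large, and in particular $t_0\ge T$.

If $\lambda=1$, let $t_2=t_1$. If $\lambda=-1$, let $t_2$ correspond to the time $\tau_2$ of Proposition \ref{prop:focus}, with $H=4c_0/\ep$. In both cases $t_2-t_1=O(\sqrt{t_1})$. Through \eqref{eq:ansatz} we obtain a solution $\bar f$ of \eqref{eq:VY} on $[t_0,t_2]$, of infinite mass, with density $\bar\rho$ and field $\bar E$.

\smallskip\noindent\textbf{Step 2. The initial datum.}
Let $f$ be the solution of \eqref{eq:VY} determined by
\[
\sigma(t_0)=\chi(q)\bar\sigma(t_0),\qquad \Gamma(t_0)=\Gamma_*(t_0)+\chi(q)\bar\Gamma(t_0).
\]
It is nonnegative. Since $\Gamma_*$ vanishes for $|q|\le1$, we have $f(t_0)=\bar f(t_0)$ for $|x|\le t_0$.

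By \eqref{eq:b} and \eqref{eq:seed}, $(\sigma-\sigma_*)(t_0)$ is a superposition of finitely many fixed cutoffs, modulated by $e^{i(lKq+\Phi p)}$ with $|l|\le2$ and $|\Phi|\les\Lambda\le K$. The total mass of the coefficients is $O(\A(\tau_0))$. The same holds for $(\Gamma-\Gamma_*)(t_0)$, up to a power of $t_1$. By \eqref{eq:Kalpha}, the left side of \eqref{eq:final} is therefore at most
\[
Ct_1^Ce^{CK^\alpha}e^{-\eta\Lambda/2}=e^{-(\eta/2-o(1))\Lambda}.
\]
The right side is $\ep t_0^{-1/2}e^{-C_1d\Lambda}\ge e^{-(\eta/4+o(1))\Lambda}$. Proposition \ref{prop:back} now shows that $f_0=f(1)$ is supported in $B_{R_1}$ and that $\|f_0\|_s\le C_s\ep$, with $C_s$ independent of $\ep$ and $t_1$.

\smallskip\noindent\textbf{Step 3. Comparison with the periodic solution.}
Assume in this step that
\begin{equation}\label{eq:hyp}
t\|E(t)\|_{L^\infty}\le c_0\qquad\text{on }[t_0,t_2].
\end{equation}
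Along characteristics, $\frac d{dt}(tv-x)=tE$. Hence $|v-x/t|\le c_0+o(1)$ on the support of $f$. On the support of $\bar f$ we have $|v-x/t|=o(1)$, since $1/(\kappa t)=o(1)$. The difference of the two solutions satisfies
\[
(\pr_t+v\pr_x+E\pr_v)(f-\bar f)=-(E-\bar E)\pr_v\bar f .
\]
Let $\mathcal D(t)=\iint e^{-|x|/2}|f-\bar f|\,dx\,dv$. From \eqref{eq:E},
\begin{equation}\label{eq:ED}
\int e^{-|x|/2}|E-\bar E|\,dx\le2\mathcal D,\qquad \sup_{|x|\le1}|E-\bar E|\le\mathcal D .
\end{equation}
Using $-v\sgn x\le|v-x/t|$, we obtain
\[
\mathcal D'\le\Big(\frac{c_0}2+o(1)+2\sup_x\int|\pr_v\bar f|\,dv\Big)\mathcal D .
\]
Here $\int|\pr_v\bar f|\,dv=\ep\int|\pr_pS|\,dp$. On $[t_0,t_1]$ this is at most $C\ep$, with $C$ depending only on $g$. On $[t_1,t_2]$ it is bounded independently of $t_1$. Since $\mathcal D(t_0)\les e^{-t_0/2}=e^{-4c_0t_1}$, we conclude for small $\ep$ and large $t_1$ that
\begin{equation}\label{eq:close}
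\mathcal D(t)\le e^{-c_0t_1}\qquad\text{on }[t_0,t_2].
\end{equation}

\smallskip\noindent\textbf{Step 4. The field.}
We have $\bar E=-\lambda\ep K\pr_y(t^2-K^2\pr_y^2)^{-1}n$. By \eqref{eq:exit}, its first Fourier coefficient at time $t_1$ has modulus at least $\ep\beta/(3K)$. Its period in $x$ is $2\pi t_1/K=o(1)$. If \eqref{eq:hyp} holds, then \eqref{eq:ED} and \eqref{eq:close} give
\[
\|E(t_1)\|_{L^\infty}\ge\frac{\ep\beta}{4K}.
\]
If \eqref{eq:hyp} fails, then $\|E(t)\|_{L^\infty}>c_0/t$ at some time $t\ge t_0$. For $\lambda=1$, either alternative proves (a) by \eqref{eq:K}, after replacing $\ep$ by $\ep/C_s$. For $\lambda=-1$, either alternative shows that $\sup_{t\ge t_0}t^{1+\nu}\|E(t)\|_{L^\infty}$ is as large as we wish.

\smallskip\noindent\textbf{Step 5. The density for $\lambda=-1$.}
Suppose that $t\|\rho(t)\|_{L^\infty}\le c_0$ on $[t_0,t_2]$. Then \eqref{eq:hyp} holds by \eqref{eq:E}, and so does \eqref{eq:close}. On the other hand, Proposition \ref{prop:focus} gives $t_2\bar\rho(t_2)\ge\ep H/2=2c_0$ on a subinterval of $[-1,1]$ of length at least $c\,t_1^{-\nu/2}$, with $c$ independent of $t_1$. Thus $\mathcal D(t_2)\gtrsim t_1^{-1-\nu/2}$, which contradicts \eqref{eq:close}. Therefore
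\[
\sup_{t\ge t_0}t\|\rho(t)\|_{L^\infty}>c_0,
\]
and $c_0$ does not depend on $\ep$.

To pass from $c_0$ to $L$, let $\theta=L/c_0$ and
\[
f_\theta(t,x,v)=\theta f\big(1+\theta(t-1),x,v/\theta\big).
\]
This is again a solution of \eqref{eq:VY}. Its density and field at time $t$ are $\theta^2$ times those of $f$ at time $1+\theta(t-1)\le\theta t$. If $t_0\ge\theta T$, it satisfies both lower bounds in (b). Its datum is supported in $B_{\theta R_1}$ and has norm at most $\theta^2C_s\ep$. As $\ep$ can be arbitrarily small, this proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
We treat the density for $\lambda=-1$. For $k\ge1$, let $\mathcal O_k$ be the set of $f_0\in\mathcal G^s_+$ such that $t\|\rho(t)\|_{L^\infty}>k$ for some $t\ge k$. By \eqref{eq:L1} below, $\rho(t)\in L^1$ depends continuously on $f_0$. The $L^\infty$ norm is lower semicontinuous on $L^1$, so $\mathcal O_k$ is open.

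To prove that it is dense, let $f$ be any solution with datum in $\mathcal G^s_+$. Theorem \ref{thm:2} provides a solution $f'$, with arbitrarily small datum, such that $t'\|\rho'(t')\|_{L^\infty}>k$ for some $t'\ge k$. The sum $f(t,x,v)+f'(t,x-x_0,v)$ solves \eqref{eq:VY} up to the error
\[
E(t,x)\,\pr_vf'(t,x-x_0,v)+E'(t,x-x_0)\,\pr_vf(t,x,v).
\]
Both fields are bounded and vanish at spatial infinity. Hence the error tends to zero in $L^1([1,t']\times\R^2)$ as $x_0\to\infty$. By \eqref{eq:L1} and lower semicontinuity, the datum of this sum lies in $\mathcal O_k$ for large $x_0$.

The same argument applies to the field, with $\nu=1/k$ in the $k$-th set, since $\rho\mapsto E$ is continuous from $L^1$ to $L^\infty$. Baire's theorem completes the proof.
\end{proof}

\appendix
\section{Solutions on bounded time intervals}\label{app}
We recall the standard facts used above. Let $f_0\ge0$ belong to $W^{k,1}(\R^2)$ for all $k$. By \eqref{eq:E}, velocities change by at most $Ct$ along characteristics. The embedding $W^{2,1}\subset L^\infty$ on unit squares then gives
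\[
\|\rho(t)\|_{L^\infty}\le\int_\R\ \sup_{x'\in\R,\ |v'-v|\le Ct}f_0(x',v')\,dv\les t\|f_0\|_{W^{2,1}} .
\]
Since $\|\pr_xE\|_{L^\infty}\le2\|\rho\|_{L^\infty}$, Gr\"onwall's inequality bounds $\|\nabla f\|_{L^1}$, and then all higher derivatives, on bounded time intervals. The usual iteration therefore gives a global smooth solution, in both time directions, and compact supports remain compact.

If $\bar f$ solves \eqref{eq:VY} up to an error $\mathcal R$, then subtracting the equations and using \eqref{eq:E} yields
\begin{equation}\label{eq:L1}
\frac d{dt}\|f-\bar f\|_{L^1}\le\tfrac12\|\pr_v\bar f\|_{L^1}\|f-\bar f\|_{L^1}+\|\mathcal R\|_{L^1}.
\end{equation}
This proves uniqueness and continuous dependence.

For such a solution, $\F$ belongs to every $H^k$. By characteristics, \eqref{eq:Burg} then has a smooth local solution, which continues as long as $\pr_q\Gamma$ is bounded. Finally, \eqref{eq:per} is a system of transport equations with couplings of order zero. For data compactly supported in $p$, the $H^k$ energy estimates give local existence, and continuation as long as $\|(S,a)\|_{C^1}$ is bounded.

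\end{document}
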